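\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bif}{\operatorname{Bif}}

\title{Lyapunov exponents and higher bifurcation currents of products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y_1,Y_2,\ldots$ be i.i.d.\ holomorphic maps from a connected complex manifold $\Lambda$ to $SL_d(\C)$, taking countably many values. Let $\chi(\lambda)$ be the first Lyapunov exponent of $Y_n(\lambda)\cdots Y_1(\lambda)$ and let $T=dd^c\chi$. For families of M\"obius groups, the support of $T$ is known to be the bifurcation locus $\Bif$. Under Zariski density, proximality and an exponential moment condition, we prove for every $d\ge2$ that
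$$
\supp T^k=\Bif\quad (1\le k\le m),\qquad T^k=0\quad (k>m),
$$
where $m$ is the generic rank of the map from $\Lambda$ to the characters. The case $d=2$ settles a conjecture of Deroin and Dujardin. We also show that $T^k$ is almost surely the limit of the normalised intersections of the bifurcation currents of $k$ independent random products.
\end{abstract}

\maketitle

\section{Introduction}

When i.i.d.\ matrices depend holomorphically on a parameter, their first Lyapunov exponent $\chi$ is a plurisubharmonic function of that parameter. Deroin and Dujardin \cite{DD} studied the current $T=dd^c\chi$ for families of non-elementary representations of a finitely generated group in $PSL_2(\C)$, in analogy with DeMarco's current for rational maps \cite{DeM}. They proved that the support of $T$ is the bifurcation locus of Sullivan \cite{Su}. They also proved that $T$ is the limiting distribution of the hypersurfaces on which a random element has a given trace. Martin-Baillon \cite{MB} extended the description of the support to $SL_d(\C)$.

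For rational maps, the powers $T^k$ were introduced in \cite{BB}. Their supports decrease with $k$ and record how many critical points bifurcate independently \cite{Du2}. Deroin and Dujardin conjectured that groups behave differently (see the last section of \cite{DD} and the survey \cite{Du}): if distinct parameters give non-conjugate representations, then $T^k$ should be supported on the whole bifurcation locus for every $k$ up to the dimension of the family. Their evidence was that the groups are non-discrete along any hypersurface where some element is an irrational rotation, so that bifurcations continue along it. But $T$ gives no mass to such a hypersurface, and the observation does not pass to $T\wedge T$. Astorg and Bianchi \cite{AB} proved an equality of supports of this kind for polynomial skew products. We know of no earlier proof for groups. Here we prove the conjecture, together with its extension to semigroups and to matrices of any order.

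Our starting point is the method by which Reddy \cite{R} compares eigenvalues with singular values. He cuts a product into independent blocks and shows that the singular vectors facing each other across a cut are not nearly orthogonal. We cut on both sides of the first occurrence of a prescribed word $v$. The expected loss at these cuts is bounded independently of $v$. Consequently, up to a bounded error, a multiple of $\chi$ is the sum of $\frac12\log\|v\|$ and a plurisubharmonic function. This lets us replace the factors of $T^k$, one at a time, by the currents of individual words. The use of a long periodic word inside a random sequence is familiar from the theory of random Schr\"odinger operators \cite{KM}.

Section \ref{facts} fixes the setting and lists the results we quote. Section \ref{results} begins with the main lemma (Lemma \ref{main}) and the estimates behind it. We then prove the limit theorem for $T^k$ (Theorem \ref{equi}) and describe its support in terms of words (Theorem \ref{words}). Finally we construct words that bifurcate independently, which gives Theorem \ref{support} and the conjecture (Corollary \ref{conj}).

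\section{Definitions and Facts}\label{facts}

Let $\Lambda$ be a connected complex manifold and $d\ge2$. Holomorphic maps $\Lambda\to SL_d(\C)$ form a group under pointwise multiplication. Let $\mu$ be a probability measure carried by countably many such maps, and let $\Gamma$ be the semigroup generated by its atoms. Let $Y_1,Y_2,\ldots$ be independent with law $\mu$, and put $S_n=Y_n\cdots Y_1$. We usually omit the parameter $\lambda$.

We write $\|g\|=\sigma_1(g)\ge\sigma_2(g)\ge\cdots$ for the singular values of $g$ and $r(g)$ for its spectral radius. Note that $\|g\|\ge r(g)\ge1$ and $\|g^{-1}\|\le\|g\|^{d-1}$. For a compact set $K\subset\Lambda$ put $\ell_K(g)=\sup_{K}\log\|g\|$. This is subadditive in $g$.

\begin{definition}
The measure $\mu$ is {\bf admissible} if
\begin{itemize}
\item for every compact $K$ there is $\tau>0$ with $\E e^{\tau\ell_K(Y_1)}<\infty$;
\item for every $\lambda$, the semigroup $\Gamma(\lambda)$ is Zariski dense in the complex algebraic group $SL_d(\C)$ and contains a proximal matrix, that is, one with a single eigenvalue of maximal modulus, counting multiplicity.
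\end{itemize}
\end{definition}

We assume throughout that $\mu$ is admissible. The first two Lyapunov exponents are defined by
$$
\chi=\lim_n\frac1n\E\log\|S_n\|,\qquad \chi+\chi_2=\lim_n\frac1n\E\log\|\wedge^2S_n\|.
$$
The first limit also holds almost surely at each $\lambda$. Zariski density implies strong irreducibility, so the next fact applies. It is due to Furstenberg and to Guivarc'h and Raugi; see Theorem 4.28 and Chapter 10 of \cite{BQ}.

\begin{fact}\label{rmt}
Fix $\lambda$. Then $\frac1n\E\log\|S_nx\|$ and $\frac1n\E\log\|S_n^*x\|$ converge to $\chi$, uniformly over unit vectors $x$. Moreover $\chi>\chi_2$.
\end{fact}

The functions $\chi$ and $\log r(g)$ are the decreasing limits of $2^{-j}\E\log\|S_{2^j}\|$ and $2^{-j}\log\|g^{2^j}\|$. Hence they are plurisubharmonic (psh). The second is continuous, and Lemma \ref{estimates} shows that the first is too.

\begin{definition}
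The {\bf bifurcation currents} of $\mu$ and of $g\in\Gamma$ are
$$T=dd^c\chi,\qquad T_g=dd^c\log r(g).$$
The {\bf bifurcation locus} $\Bif$ is the closure of $\bigcup_{g\in\Gamma}\supp T_g$.
\end{definition}

\begin{remark}\label{green}
For $x\in\C$, let $G(x)$ be the logarithm of the largest modulus of a root of $t^2-xt+1$. This is the Green function of $[-2,2]$, and $dd^cG$ is a positive measure with support $[-2,2]$. When $d=2$ we have $\log r(g)=G(\tr g)$. So $T_g$ vanishes on a connected open set exactly when $\tr g$ is constant there or omits $[-2,2]$. Thus $\Bif$ is the set of parameters near which some element changes type, as in \cite{DD,Su}.
\end{remark}

\begin{definition}
A holomorphic tangent vector $\xi$ at $\lambda$ is {\bf trivial} if $\partial_\xi\tr g=0$ for all $g\in\Gamma$. The {\bf rank at} $\lambda$ is the codimension of the space of trivial vectors. The {\bf rank} $m$ of the family is the maximum of these numbers.
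\end{definition}

Since $\Lambda$ is connected, the rank equals $m$ outside a proper analytic subset. For the following fact see \cite{BT} and Chapter III, Section 3 of \cite{Dem}.

\begin{fact}\label{BT}
If $u$ is continuous and psh and $R$ is a closed positive current, then $dd^cu\wedge R:=dd^c(uR)$ is closed and positive. For continuous psh functions $u_1,\ldots,u_k$, the product $dd^cu_1\wedge\cdots\wedge dd^cu_k$ is symmetric, additive in each factor, and continuous under locally uniform convergence. If a compact set $K'$ lies in the interior of a compact set $K$, the mass of this product on $K'$ is at most $C_{K,K'}\prod_i\sup_K|u_i|$.
\end{fact}

We also use two standard properties of complex linear algebraic groups. The second follows from complete reducibility.

\begin{fact}\label{alg}
The Zariski closure of a subsemigroup is a subgroup. Every algebraic cocycle of $SL_d(\C)$ with values in a finite dimensional rational representation is a coboundary.
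\end{fact}

\section{Lemmas and Theorems}\label{results}

In the first three lemmas a compact set $K\subset\Lambda$ is fixed and $\ell=\ell_K$. All estimates are uniform in $\lambda\in K$. The positive constants $C,c$ depend only on $\mu$, on $K$, and on $\epsilon$ where it appears. They may change from line to line.

The first lemma is a locally uniform form of classical estimates of Le Page and Guivarc'h (compare \cite{LP} and Chapter 14 of \cite{BQ}). Part (iv) is proved by the trace argument of \cite{R}.

\begin{lemma}\label{estimates}
The function $\chi$ is continuous. For $\epsilon>0$, $n\ge1$ and unit vectors $x,y$,
\begin{enumerate}
\item[(i)] $\P\big(|\log\|S_n\|-n\chi|>\epsilon n\big)\le Ce^{-cn}$;
\item[(ii)] $\P\big(\sigma_2(S_n)>e^{-cn}\sigma_1(S_n)\big)\le Ce^{-cn}$;
\item[(iii)] $\P\big(|\langle S_nx,y\rangle|<e^{-2j}\|S_n\|\big)\le Ce^{-cj}$ for $1\le j\le n$;
\item[(iv)] $\P\big(|\log r(S_n)-n\chi|>\epsilon n\big)\le Ce^{-cn}$.
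\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\lambda_0\in K$, write $\gamma=\chi(\lambda_0)$ and $\gamma'=\chi_2(\lambda_0)$, and let $0<\delta<\frac1{20}\min(1,\gamma-\gamma')$. By Fact \ref{rmt} there is an integer $b$ such that, at $\lambda_0$ and for all unit $x$,
$$
|\E\log\|S_bx\|-b\gamma|<\delta b,\quad |\E\log\|S_b^*x\|-b\gamma|<\delta b,\quad \E\log\|\wedge^2S_b\|<b(\gamma+\gamma'+\delta).
$$
The expectations are continuous in $(\lambda,x)$, so these inequalities persist on a neighbourhood of $\lambda_0$ in $K$.

Cut $S_n$ into blocks of $b$ steps and a shorter remainder. Given the past, the increment of $\log\|S_nx\|$ over a block has mean within $\delta b$ of $b\gamma$. Its absolute value is at most $d$ times the sum of $\ell(Y_i)$ over the block, which has an exponential moment and is independent of the past. Chernoff's bound therefore applies, uniformly on the neighbourhood. It applies likewise to $S_n^*y$ and, by submultiplicativity, to the upper tail of $\log\|\wedge^2S_n\|$. We estimate $\|S_n\|$ using the vectors of a basis. Outside an event of probability $Ce^{-cn}$ we find that $\log\|S_nx\|$, $\log\|S_n^*y\|$ and $\log\|S_n\|$ are within $2\delta n$ of $n\gamma$, and that
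$$\log\|\wedge^2S_n\|\le n(\gamma+\gamma'+2\delta).$$
In particular $|\chi-\gamma|\le2\delta$ on the neighbourhood, and $\sigma_2(S_n)/\sigma_1(S_n)\le e^{-14\delta n}$ outside that event. Since $\delta$ can be arbitrarily small and $K$ is compact, this proves the continuity of $\chi$, (i) and (ii).

Write $S_n=\sigma_1uv^*+S'$ with unit vectors $u,v$ and $\|S'\|=\sigma_2$. Outside the same event, $|\langle x,v\rangle|$ and $|\langle u,y\rangle|$ are at least $e^{-4\delta n}-e^{-14\delta n}$. For large $n$ this gives $|\langle S_nx,y\rangle|\ge e^{-9\delta n}\sigma_1$. By compactness,
\begin{equation}\label{one}
\P\big(|\langle S_nx,y\rangle|<e^{-n}\|S_n\|\big)\le Ce^{-cn}.
\end{equation}

For (iii), write $S_n=BS_j$ and let $v_B$ be a top right singular vector of $B$. It is independent of $S_j$. By \eqref{one}, outside an event of probability $Ce^{-cj}$,
$$\|S_nx\|\ge\|B\|\,|\langle S_jx,v_B\rangle|\ge e^{-j}\|S_n\|.$$
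Now apply \eqref{one} to the last $j$ factors of $S_n$ and the direction of $S_{n-j}x$. This gives $|\langle S_nx,y\rangle|\ge e^{-j}\|S_nx\|$ outside another such event, and (iii) follows.

For (iv), put $j=\lceil\eta n\rceil$ with $\eta>0$ small, and write $S_n=BX$ with $X=S_{n-j}$. If $u,v$ are top left and right singular vectors of $X$, then
$$
|\tr S_n|\ge\sigma_1(X)|\langle Bu,v\rangle|-d\,\|B\|\,\sigma_2(X).
$$
Apply \eqref{one} to $B$ and (ii) to $X$. For $\eta$ small and $n$ large, outside an event of probability $Ce^{-cj}$,
$$d\,r(S_n)\ge|\tr S_n|\ge\tfrac12e^{-j}\|B\|\|X\|\ge\tfrac12e^{-j}\|S_n\|.$$
Since $r(S_n)\le\|S_n\|$, part (iv) follows from (i) on taking $\eta<\epsilon/2$.
\end{proof}

For three matrices in $SL_d(\C)$ define the loss
$$
D(A,S,B)=\log\|A\|+\log\|S\|+\log\|B\|-\log\|ASB\|\ \ge0.
$$

\begin{lemma}\label{loss}
Let $S$ have the law of $S_n$, and let $(A,B)$ be a random pair in $\Gamma\cup\{I\}$ independent of $S$. Put $Z=\ell(A)+\ell(S)+\ell(B)$. Then
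$$\E D(A,S,B)\le C+Ce^{-cn}(\E Z^2)^{1/2}.$$
Moreover, for all $n\geq1$,
\begin{equation}\label{mean}
n\chi\le\E\log\|S_n\|\le n\chi+C.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_B$ be a top left singular vector of $B$ and $v_A$ a top right singular vector of $A$. Then $\|ASB\|\ge\|A\|\|B\||\langle Su_B,v_A\rangle|$. By Lemma \ref{estimates}(iii), $\P(D>2j)\le Ce^{-cj}$ for $j\le n$. Hence $\E[D;D\le2n]\le C$. Also $D\le Z$, because $\|ASB\|\ge1$. The Cauchy--Schwarz inequality now bounds $\E[D;D>2n]$ as required.

Put $a_n=\E\log\|S_n\|$. Subadditivity gives $a_n\ge n\chi$. Taking $A$ and $B$ to be independent copies of $S_n$, we have $\E Z^2\le Cn^2$ and so $a_{3n}\ge3a_n-C$. Iteration gives $3^{-j}a_{3^jn}\ge a_n-C/2$. Let $j\to\infty$.
\end{proof}

The next lemma is the heart of the argument. The point is that $C$ does not depend on $v$.

\begin{lemma}\label{main}
There is a constant $C$ with the following property. For every $v\in\Gamma$ there are an integer $L\ge1$ and a continuous psh function $\psi$ on $\Lambda$ such that
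$$
\sup_K\Big|L\chi-\tfrac12\log\|v\|-\psi\Big|\le C.
$$
\end{lemma}

\begin{proof}
Choose $l$ with $p=\P(S_l=v)>0$ and put $J=\lceil1/p\rceil$. Let $M$ be a large integer, chosen below, and let $L=J(l+2M)$. Group the factors of $S_L$ as
$$
S_L=X_J\cdots X_1,\qquad X_i=P_iQ_iP_i',
$$
where $P_i$ and $P_i'$ consist of $M$ steps each and $Q_i$ of $l$ steps. Let $\nu$ be the first index $i$ with $Q_i=v$, and let $\nu=\infty$ if there is none. Then
$$q:=\P(\nu<\infty)=1-(1-p)^J>\tfrac12.$$
The law of $\nu$ does not depend on $M$.

On the event $\nu=i$ we have $S_L=A_iP_ivP_i'B_i$, where $A_i=X_J\cdots X_{i+1}$ and $B_i=X_{i-1}\cdots X_1$. Therefore
\begin{equation}\label{split}
\begin{split}
\log\|S_L\|={}&\log\|v\|+\log\big(\|A_i\|\|P_i\|\|P_i'\|\|B_i\|\big)\\
&-D(A_i,P_i,vP_i'B_i)-D(v,P_i',B_i).
\end{split}
\end{equation}
The event $\nu=i$ depends only on the $Q$'s. Conditionally on it, $P_i$ and $P_i'$ still have the law of $S_M$, and they are independent of each other and of $(A_i,B_i)$.

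So Lemma \ref{loss} applies to both losses in \eqref{split}, under the conditional law. In both cases $Z\le\sum_{t\le L}\ell(Y_t)$, whence $\E[Z^2\mid\nu=i]\le CL^2/\P(\nu=i)$. Summing over the values of $i$ with $\P(\nu=i)>0$, the total expected loss on $\{\nu<\infty\}$ is at most
$$
\sum_{i}\P(\nu=i)\Big(C+\frac{CLe^{-cM}}{\sqrt{\P(\nu=i)}}\Big)\le C+CJ^2(l+2M)e^{-cM}.
$$
Since $J$ and $l$ are fixed, we can choose $M$ so that the last term is at most $1$. Define
$$
\psi=(q-\tfrac12)\log\|v\|+\E\big[\log\big(\|A_\nu\|\|P_\nu\|\|P_\nu'\|\|B_\nu\|\big);\,\nu<\infty\big]+\E\big[\log\|S_L\|;\,\nu=\infty\big].
$$
The events involved do not depend on $\lambda$. Thus $\psi$ is a locally uniformly convergent sum of continuous psh functions with non-negative coefficients. By \eqref{split}, $\E\log\|S_L\|$ differs from $\frac12\log\|v\|+\psi$ by at most $C+1$ on $K$. Now use \eqref{mean}.
\end{proof}

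Our first theorem expresses $T^k$ through the currents of individual words.

\begin{theorem}\label{equi}
Let $(S_n^1),\ldots,(S_n^k)$ be independent copies of the sequence $(S_n)$. With probability one, in the sense of currents on $\Lambda$,
$$
\lim_{n\to\infty}\frac1{n^k}\,T_{S_n^1}\wedge\cdots\wedge T_{S_n^k}=T^k.
$$
\end{theorem}

\begin{proof}
Put $u_n^j=\frac1n\log r(S_n^j)$ and
$$R_n^j=dd^cu_n^1\wedge\cdots\wedge dd^cu_n^{j-1}\wedge T^{k-j}.$$
The difference between the $n$-th current and $T^k$ is $\sum_{j=1}^k dd^c\big((u_n^j-\chi)R_n^j\big)$. Let $\|R_n^j\|$ be the mass measure of $R_n^j$ for a fixed Hermitian metric. It suffices to show that $\int_{K'}|u_n^j-\chi|\,d\|R_n^j\|\to0$ almost surely, for every compact $K'$.

Choose a compact $K$ containing $K'$ in its interior, and put $C_0=1+\E\ell_K(Y_1)$. By the strong law of large numbers, almost surely $0\le u_n^i\le C_0$ on $K$ for all $i$ and all large $n$. Let $\mathcal A_n$ be the event that this bound holds for all $i<j$. On $\mathcal A_n$ we have $\|R_n^j\|(K')\le C$, by Fact \ref{BT}.

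Both $\mathcal A_n$ and $R_n^j$ are independent of $u_n^j$. By Fubini's theorem and Lemma \ref{estimates}(iv),
$$
\E\Big[\|R_n^j\|\big(\{\lambda\in K':|u_n^j-\chi|>\epsilon\}\big);\,\mathcal A_n\Big]\le C_\epsilon e^{-c_\epsilon n}.
$$
This is summable, so the mass of that set tends to zero almost surely. The upper limit of the integrals is therefore at most $C\epsilon$. Let $\epsilon\to0$ along a sequence.
\end{proof}

\begin{theorem}\label{words}
Let $U\subset\Lambda$ be open and $k\ge1$. Then $T^k=0$ on $U$ if and only if $T_{g_1}\wedge\cdots\wedge T_{g_k}=0$ on $U$ for all $g_1,\ldots,g_k\in\Gamma$. In particular $\supp T=\Bif$.
\end{theorem}

\begin{proof}
If all these products vanish on $U$, then so does $T^k$, by Theorem \ref{equi}. For the converse we prove that, for every closed positive current $R$ of pure bidegree on $U$ and every $g\in\Gamma$,
\begin{equation}\label{replace}
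T\wedge R=0\quad\Longrightarrow\quad T_g\wedge R=0.
\end{equation}
Let $\varphi$ be a strongly positive test form of bidegree complementary to that of $T\wedge R$, with compact support $K\subset U$. For a continuous function $u$ put
$$\Phi(u)=\int u\,dd^c\varphi\wedge R.$$
Then $|\Phi(u)|\le C_\varphi\sup_K|u|$, we have $\Phi(u)\ge0$ whenever $u$ is psh, and $\Phi(\chi)=0$. By Lemma \ref{main}, for every $v\in\Gamma$,
$$
0\le\tfrac12\Phi(\log\|v\|)\le\Phi\big(\tfrac12\log\|v\|+\psi-L\chi\big)\le C\,C_\varphi.
$$
Take $v=g^n$ and divide by $n$. The functions $\frac1n\log\|g^n\|$ converge boundedly on $K$ to $\log r(g)$. Hence $\Phi(\log r(g))=0$. As $\varphi$ is arbitrary, \eqref{replace} follows.

If $T^k=0$ on $U$, apply \eqref{replace} successively with $R=T^{k-1}$, then $R=T_{g_1}\wedge T^{k-2}$, and so on.
\end{proof}

It remains to find, near any point of $\Bif$, $m$ words whose currents have a non-zero product. We need two preliminary lemmas.

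Fix $\lambda$ and a subspace $V$ of the holomorphic tangent space at $\lambda$. Let
$$\mathcal J=SL_d(\C)\ltimes(\mathfrak{sl}_d\otimes V^*),$$
which is a connected algebraic group. The {\bf jet} of $g\in\Gamma$ along $V$ is
$$\jmath(g)=\big(g(\lambda),\ \xi\mapsto(\partial_\xi g)\,g(\lambda)^{-1}\big)\in\mathcal J.$$
The map $\jmath$ is a homomorphism.

\begin{lemma}\label{jets}
Suppose that $V$ contains no non-zero trivial vector. Then $\jmath(\Gamma)$ is Zariski dense in $\mathcal J$. If $O\subset\mathcal J$ is non-empty and Zariski open, then with positive probability $\jmath(S_n)\in O$ for infinitely many $n$.
\end{lemma}

\begin{proof}
The Zariski closure $\mathcal H$ of $\jmath(\Gamma)$ is a group which projects onto $SL_d(\C)$. The kernel of this projection is an invariant subspace of $\mathfrak{sl}_d\otimes V^*$. Since $\mathfrak{sl}_d$ is irreducible, the kernel is $\mathfrak{sl}_d\otimes V'$ for some subspace $V'\subset V^*$.

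Suppose that $V'\ne V^*$, and choose $\xi\ne0$ in $V$ annihilated by $V'$. Evaluation at $\xi$ maps $\mathcal H$ onto the graph of an algebraic cocycle $SL_d(\C)\to\mathfrak{sl}_d$. By Fact \ref{alg} there is a matrix $X$ with $\partial_\xi g=Xg-gX$ for all $g\in\Gamma$. Then $\xi$ is trivial, which is a contradiction. So $\mathcal H=\mathcal J$.

It follows that the Zariski open sets $\jmath(f)^{-1}O$, $f\in\Gamma$, cover $\mathcal J$. Finitely many of them suffice. Let these be given by $f_1,\ldots,f_t$, and choose $n_i$ with $\P(S_{n_i}=f_i)>0$. For every $n$,
$$\sum_i\P\big(\jmath(S_{n+n_i})\in O\big)\ge\min_i\P(S_{n_i}=f_i).$$
Hence $\limsup_n\P(\jmath(S_n)\in O)>0$, and Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{wall}
Suppose that $m\ge2$ and that the open set $U$ meets $\Bif$. There are $w\in\Gamma$ and an open set $U'\subset U$ such that
\begin{enumerate}
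\item[(i)] the rank is $m$ at every point of $U'$;
\item[(ii)] on $U'$ the eigenvalues $\alpha_1,\ldots,\alpha_d$ of $w$ are distinct and holomorphic, and $|\alpha_i|<\min(|\alpha_1|,|\alpha_2|)$ for $i\ge3$;
\item[(iii)] $d(\alpha_2/\alpha_1)$ does not vanish on $U'$, and $|\alpha_1|=|\alpha_2|$ at some point of $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $U$ is a coordinate ball. Choose $\lambda_*\in U$ of rank $m$, and vectors $\xi_1,\xi_2$ at $\lambda_*$ spanning a plane that contains no non-zero trivial vector. Extend them to constant vector fields.

Where a map $g$ has distinct eigenvalues $\alpha_i$, put $p_i=(\partial_{\xi_1}\log\alpha_i,\partial_{\xi_2}\log\alpha_i)\in\C^2$ and form the product
$$
\prod_{i\ne j}(p_i-p_j)_1\prod_{i,j,l\ \mathrm{distinct}}\det(p_i-p_j,\,p_i-p_l).
$$
This is symmetric in the eigenvalues. After multiplication by a high power of the discriminant, it becomes a regular function $\Delta$ of the jet of $g$, vanishing wherever the discriminant does. Diagonal jets show that $\Delta\not\equiv0$.

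By Theorem \ref{words}, $T\ne0$ on $U$. By Theorem \ref{equi}, almost surely $T_{S_n}\ne0$ on $U$ for all large $n$. So Lemma \ref{jets} provides $w\in\Gamma$ with $T_w\ne0$ on $U$ and with $\Delta\ne0$ for the jet of $w$ at $\lambda_*$.

Outside a proper analytic subset of $U$, the rank is $m$ and $\Delta\ne0$ for the jet of $w$. Proper analytic sets are removable for continuous pluriharmonic functions. Hence there is a ball in the complement on which $\log r(w)=\max_i\log|\alpha_i|$ is not pluriharmonic.

In this ball, the forms $d\log(\alpha_i/\alpha_j)$ and $d\log(\alpha_i/\alpha_l)$ are linearly independent for distinct $i,j,l$. The set where three moduli coincide is therefore a finite union of closed submanifolds of real codimension two. Its complement in the ball is connected and dense. If the maximum were attained by a single index at every point of that complement, the index would be constant and $\log r(w)$ would be pluriharmonic. So at some point exactly two indices attain the maximum. Call them $1$ and $2$, and let $U'$ be a small neighbourhood of that point.
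\end{proof}

We now magnify the parameter space near the wall $|\alpha_1|=|\alpha_2|$. High powers of $w$ then converge to a continuous family of matrices, much as in the geometric limits of cyclic M\"obius groups studied by J{\o}rgensen \cite{J}. The freedom in this family lets us make several traces vanish at once.

\begin{lemma}\label{independent}
Suppose that $m\ge2$ and that the open set $U$ meets $\Bif$. Then there are $g_1,\ldots,g_m\in\Gamma$ such that $T_{g_1}\wedge\cdots\wedge T_{g_k}\ne0$ on $U$ for every $k\le m$.
\end{lemma}

\begin{proof}
{\bf Step 1: the base point.} Take $w$ and $U'$ from Lemma \ref{wall}. After shrinking $U'$, choose coordinates $(\zeta,y)$ with $\alpha_2/\alpha_1=e^\zeta$. The wall $\Sigma=\{\operatorname{Re}\zeta=0\}$ is non-empty. Let $\Pi_1,\Pi_2$ be the rank one spectral projections of $w$ for $\alpha_1,\alpha_2$. To $h\in\Gamma$ we attach the holomorphic functions
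$$
a_1=\tr(h\Pi_1),\qquad a_2=\tr(h\Pi_2),\qquad b=\tr(h\Pi_1h\Pi_2).
$$
Consider the points of $\Sigma$ where $|a_1|=|a_2|\ne0$ and $d_y(a_1/a_2)\ne0$. They meet each slice $\zeta=\mathrm{const}$ in a real hypersurface, so they form a null subset of $\Sigma$. Since $\Gamma$ is countable, we can choose $\lambda_1=(\zeta_1,y_1)\in\Sigma$ such that $\theta=e^{\zeta_1}$ is not a root of unity and, for every $h$, at $\lambda_1$,
\begin{equation}\label{generic}
a_1a_2\ne0\ \text{ and }\ d_y(a_1/a_2)\ne0\quad\Longrightarrow\quad|a_1|\ne|a_2|.
\end{equation}
The trivial vectors at $\lambda_1$ have codimension $m$. So we can fix a subspace $V\subset\ker d\zeta$ of dimension $m-1\ge1$ containing no non-zero trivial vector.

{\bf Step 2: limits of words.} Put $W(z)=\Pi_1+z\Pi_2$. The matrix $hW(z_1)hW(z_2)$ has rank at most two, and its trace is
$$
F(z_1,z_2)=a_1^2+b(z_1+z_2)+a_2^2z_1z_2.
$$
The second elementary symmetric function of its eigenvalues is $z_1z_2(a_1a_2-b)^2$.

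Let $\kappa\in\{1,-1\}$. Call $(h,z_1,z_2)\in\Gamma\times(\C^*)^2$ a {\em $\kappa$-triple} if $\kappa\log|z_i|>0$ for $i=1,2$ and if, at $\lambda_1$, we have $a_1a_2\ne b$ and $F(z_1,z_2)=0$. For such a triple put
$$
Z_i(s)=\frac{z_i}{|z_i|}\,|z_i|^{\kappa s},\qquad s\in\C,
$$
so that $Z_i(\kappa)=z_i$. Let $f(s,y)$ be $F(Z_1(s),Z_2(s))$ with the coefficients evaluated at $(\zeta_1,y)$. Then $f(\kappa,y_1)=0$.

Since $\theta$ is an irrational rotation, there are positive integers $n_i=n_i(N)$ with
$$n_i/N\to\kappa\log|z_i|,\qquad\theta^{n_i}\to z_i/|z_i|\qquad(N\to\infty).$$
Substitute $\zeta=\zeta_1+s/N$. Then $(\alpha_2/\alpha_1)^{n_i}=\theta^{n_i}e^{n_is/N}\to Z_i(s)$, while $(\alpha_j/\alpha_1)^{n_i}\to0$ for $j\ge3$. Hence, uniformly for $(s,y)$ near $(\kappa,y_1)$,
\begin{equation}\label{limit}
\alpha_1^{-n_1-n_2}\,hw^{n_1}hw^{n_2}\longrightarrow hW(Z_1(s))\,hW(Z_2(s)),
\end{equation}
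where $h$, $\Pi_1$ and $\Pi_2$ on the right are evaluated at $(\zeta_1,y)$.

{\bf Step 3: independence.} We claim that, for at least one $\kappa$, there are $m$ $\kappa$-triples whose functions $f$ have linearly independent differentials at $(\kappa,y_1)$.

Suppose not. The space $\C\partial_s\oplus V$ has dimension $m$. So for each $\kappa$ it contains a non-zero vector $c^\kappa\partial_s+\xi^\kappa$ on which $df(\kappa,y_1)$ vanishes for every $\kappa$-triple. Fix also a non-zero $\xi^0\in V$. We choose $h\in\Gamma$ such that, at $\lambda_1$,
\begin{equation}\label{choice}
a_1a_2b\ne0,\qquad a_1^2a_2^2\ne b^2,\qquad\partial_\xi(a_1/a_2)\ne0\ \text{ for each non-zero }\xi\in\{\xi^0,\xi^1,\xi^{-1}\}.
\end{equation}
Each of these is a non-empty Zariski open condition on the jet of $h$ along $V$. For the last, note that $\partial_\xi(a_1/a_2)$ is affine in $\partial_\xi h$. Its linear part is the differential of the non-constant function $x\mapsto\tr(x\Pi_1)/\tr(x\Pi_2)$ on $SL_d(\C)$. So $h$ exists by Lemma \ref{jets}.

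By \eqref{generic}, $|a_1|\ne|a_2|$ at $\lambda_1$. Let $\kappa$ be the sign of $\log|a_1/a_2|$, and drop it from the notation for $c^\kappa$ and $\xi^\kappa$. By \eqref{choice}, the polynomial $F$ at $\lambda_1$ is irreducible, and its zero set is the graph of the M\"obius map
$$
z_2=\phi(z_1)=-\frac{a_1^2+bz_1}{b+a_2^2z_1}.
$$
The two roots of $F(z,z)$ have product $a_1^2/a_2^2$. One of them, say $z_0$, therefore satisfies $\kappa\log|z_0|>0$. As $\phi(z_0)=z_0$, the triple $(h,z,\phi(z))$ is a $\kappa$-triple for all $z$ in a small disc about $z_0$.

Let $F_1,F_2$ be the partial derivatives of $F$, and let $\dot F$ be the polynomial obtained by differentiating the coefficients of $F$ along $\xi$. For $z$ in the disc, our assumption says that
\begin{equation}\label{tangent}
\dot F+\kappa c\,\big(zF_1\log|z|+\phi F_2\log|\phi|\big)=0,
\end{equation}
with everything evaluated at $(z,\phi(z))$. Put $\beta=z\phi'/\phi$. Differentiating $F(z,\phi(z))=0$ gives $zF_1=-\beta\phi F_2$. Applying $\partial/\partial\bar z$ to \eqref{tangent}, we obtain
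$$
c\,\phi F_2\,\frac{\bar\beta-\beta}{2\bar z}=0.
$$
Here $\phi F_2\ne0$ on the disc. The rational function $\beta$ has a pole at $-a_1^2/b$, so it is not constant and cannot be real throughout the disc. Hence $c=0$.

By \eqref{tangent}, $\dot F$ now vanishes on an open piece of the irreducible curve $F=0$. It has degree at most one in each variable, so it is a constant multiple of $F$. Comparing the constant terms and the coefficients of $z_1z_2$ gives $\partial_\xi(a_1/a_2)=0$. Then $\xi=0$ by \eqref{choice}. This contradicts $c\,\partial_s+\xi\ne0$ and proves the claim.

{\bf Step 4: the currents.} Take $m$ triples as in Step 3, with functions $f_1,\ldots,f_m$. Let $g_{1,N},\ldots,g_{m,N}\in\Gamma$ be the corresponding words $hw^{n_1}hw^{n_2}$.

At $(\kappa,y_1)$, each limit in \eqref{limit} has exactly two non-zero eigenvalues, and they are opposite. So on a fixed small ball about $(\kappa,y_1)$, and for large $N$, two eigenvalues of the left side of \eqref{limit} dominate all the others. Their sum $f_{j,N}$ and their product $e_{j,N}$ are holomorphic. These converge uniformly to $f_j$ and to a function $e_j$ without zeros. Choose convergent square roots and put $x_{j,N}=f_{j,N}/\sqrt{e_{j,N}}$. With $G$ as in Remark \ref{green},
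$$
\log r(g_{j,N})=(n_1+n_2)\log|\alpha_1|+\tfrac12\log|e_{j,N}|+G(x_{j,N}).
$$
The first two terms are pluriharmonic, so $T_{g_{j,N}}=dd^cG(x_{j,N})$ on this ball.

The maps $(x_{1,N},\ldots,x_{m,N})$ converge uniformly to $(f_j/\sqrt{e_j})_{j\le m}$. The limit vanishes at $(\kappa,y_1)$ and is a submersion there. For large $N$ the approximating map therefore has a zero nearby at which it is a submersion, and this zero corresponds to a point of $U'$. Near that point, take $x_{1,N},\ldots,x_{m,N}$ as the first $m$ coordinates. Then $T_{g_{1,N}}\wedge\cdots\wedge T_{g_{k,N}}$ is the pull-back of the product measure $(dd^cG)^{\otimes k}$ by a coordinate projection. It is non-zero because $0\in\supp dd^cG$.
\end{proof}

We can now determine the supports of all the powers of $T$.

\begin{theorem}\label{support}
Let $\mu$ be admissible and let $m$ be the rank of the family. Then
$$
\supp T^k=\Bif\quad\text{for }1\le k\le m,\qquad T^k=0\quad\text{for }k>m.
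$$
\end{theorem}

\begin{proof}
Theorem \ref{words} gives the case $k=1\le m$, and also the inclusion $\supp T^k\subset\Bif$ for every $k$. If $2\le k\le m$, Lemma \ref{independent} and Theorem \ref{words} show that $T^k\ne0$ on every open set meeting $\Bif$.

Let $k>m$. We have $\log r(g)=u\circ P_g$, where $P_g:\Lambda\to\C^{d-1}$ lists the non-constant coefficients of the characteristic polynomial, and $u$ is a continuous psh function on $\C^{d-1}$. Approximate $u$ locally uniformly by smooth psh functions $u_\epsilon$. The components of $P_g$ are polynomials in the traces of the powers of $g$. Hence every term of $\bigwedge_{j\le k}dd^c(u_\epsilon\circ P_{g_j})$ contains a wedge product of $k$ differentials of traces, and so vanishes. By Fact \ref{BT}, $T_{g_1}\wedge\cdots\wedge T_{g_k}=0$ for all $g_1,\ldots,g_k$. Now apply Theorem \ref{words}.
\end{proof}

The conjecture of Deroin and Dujardin is a special case.

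\begin{corollary}\label{conj}
Let $H$ be a finitely generated group, and let $(\rho_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of non-elementary representations of $H$ in $PSL_2(\C)$, no two of which are conjugate. Take a probability measure on $H$ which has an exponential moment for the word length and whose support generates $H$ as a semigroup. Let $T$ be the associated bifurcation current. Then $\supp T^k=\Bif$ for every $1\le k\le\dim\Lambda$.
\end{corollary}

\begin{proof}
The assertion is local, so we may assume that $\Lambda$ is a ball. For each $g$ in the support of the measure, lift $\lambda\mapsto\rho_\lambda(g)$ to a holomorphic map into $SL_2(\C)$. Let $\mu$ be the resulting measure on the lifts. Norms and spectral radii do not depend on the lifts, so neither do $T$ and $\Bif$. A non-elementary group is Zariski dense and contains a loxodromic element, and $\ell_K$ is bounded by a multiple of the word length. Hence $\mu$ is admissible.

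Suppose that $m<\dim\Lambda$. Near a point of rank $m$, choose $m$ traces with independent differentials. All traces are locally constant on the common level sets of these $m$ traces, and the level sets have positive dimension. Irreducible representations with equal traces are conjugate, which contradicts the hypothesis. So $m=\dim\Lambda$, and Theorem \ref{support} applies.
\end{proof}

\begin{remark}
Consider the non-elementary representations of a free group of rank $p\ge2$ in $PSL_2(\C)$. Here $m=3p-3$, and by \cite{Su} the complement of $\Bif$ consists of the Schottky representations. On the non-elementary part of the character variety, the measure $T^{3p-3}$ is therefore supported on exactly the complement of Schottky space. In particular it charges every neighbourhood of every non-elementary boundary point of that space.
\end{remark}

\begin{remark}
For $d=2$, the current $T_g$ is the average over $\vartheta$ of the divisors $\{\tr g=2\cos\vartheta\}$. Theorem \ref{equi} thus describes the parameters at which $k$ independent random words are simultaneously elliptic, on average over the rotation angles. We do not prove the corresponding statement for prescribed traces,  which for $k=1$ is in \cite{DD}. The proofs of Theorems \ref{equi} and \ref{words} use Zariski density only through Fact \ref{rmt}, so these two theorems hold for all strongly irreducible proximal families.
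\end{remark}

\end{document}
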